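# Six points: the exact range of Haiman's theorem on the diagonal ideal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haiman proved that the alternating polynomials generate the ideal of the big diagonal of $(\mathbb C^2)^n$, and his polygraph conjecture predicted the same for $(\mathbb C^d)^n$. We prove that this holds if and only if $d\le2$ or $n\le5$. The same condition decides the corresponding statement for every power, and it decides whether the isospectral Hilbert scheme is normal.

## 1. Introduction

Let $S$ be the ring of polynomial functions of $n\ge2$ points $p_i=(x_i,y_i,z_i,\dots)\in\mathbb C^d$. Let $I_{ij}$ be the ideal of $\{p_i=p_j\}$, and put
$$I^{(m)}=\bigcap_{i<j}I_{ij}^m,\qquad I=I^{(1)}.$$
Let $J$ be the ideal generated by the polynomials that are alternating in the points. Then $J^m\subseteq I^{(m)}$.

The blowup $X_{n,d}$ of $J$ is the *isospectral Hilbert scheme* over the principal component of $\operatorname{Hilb}^n(\mathbb C^d)$ [H1, §§3.4, 5.2]. The *polygraph ring* $R(n,\ell)$ is the image of
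$$S[q_1,\dots,q_\ell]\longrightarrow\prod_{f:[\ell]\to[n]}S,\qquad q_a\longmapsto(p_{f(a)})_f,$$
where the $q_a$ are further points of $\mathbb C^d$.

### Previous results

For $d=2$, Haiman [H1] proved that $R(n,\ell)$ is free over $\mathbb C[\mathbf x]=\mathbb C[x_1,\dots,x_n]$. He deduced that $J^m=I^{(m)}$ and that $X_{n,2}$ is normal and Cohen–Macaulay. These results are the core of his proof of the $n!$ and Macdonald positivity conjectures.

His Conjectures 5.2.1 and 5.2.2 predict normality, Cohen–Macaulayness and polygraph freeness in every dimension. Freeness would again give $J^m=I^{(m)}$, and in particular $J=I$. For $d\ge3$, the best results I know are these.

- Lee [L] disproved Cohen–Macaulayness for $(n,d)=(9,8)$.
- Ercan [E] proved that $X_{n,d}$ is not normal for $n\ge96$ if $d=3$, for $n\ge20$ if $d=4$, and for $n\ge10$ if $d\ge5$. In these ranges he showed that $J^m\ne I^{(m)}$ for sufficiently large $m$, and that $R(n,\ell)$ is not free for sufficiently large $\ell$. He also showed that $X_{n,d}$ is regular in codimension one for $n\le9$.
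- Agostini and Park [AP] proved that $J$ and $I$ have the same symmetric elements when $n=3$.

These results leave open whether $J=I$. Ercan also poses the problem of finding the least $n$ for which $X_{n,3}$, or $X_{n,4}$, is not normal [E, §1].

### New results

**Theorem A.** *The following are equivalent.*

1. *$d\le2$ or $n\le5$.*
2. *$J=I$.*
3. *$J^m=I^{(m)}$ for every $m\ge1$.*
4. *$J^m$ is integrally closed for some $m\ge1$.*
5. *$X_{n,d}$ is normal.*

This decides the equality $J^m=I^{(m)}$ for every triple $(n,d,m)$. The answer to Ercan's problem is six, in every dimension $d\ge3$.

**Theorem B.** *If $d\ge3$ and $n\ge6$, then $R(n,\ell)$ is not free over $\mathbb C[\mathbf x]$ for any $\ell\ge2$, and $X_{n,d}$ is not Cohen–Macaulay.*

I do not decide the two properties in Theorem B for $d\ge3$ and $n\le5$. Section 6 applies Theorem A to secant varieties.

### Method

Choe [C] identifies the lowest-degree equations of secant varieties of osculating varieties with sections vanishing along the big diagonal. He constructs such sections by multiplying determinants, each involving all the points.

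We instead multiply determinants on *overlapping subsets* of the points. The product still vanishes on the big diagonal if the subsets cover every pair. One such product gives the counterexample, and others drive the induction for five points. Our obstruction compares degree with symmetry type; comparisons of this kind also appear in [E].

## 2. Notation and planar tools

For $A\subseteq[n]$ with $|A|=s$ and polynomials $g_1,\dots,g_s$ on $\mathbb C^d$, put
$$\Delta_A(g_1,\dots,g_s)=\det\big(g_j(p_i)\big)_{i\in A,\ j\le s}.$$
Let $J_A\subseteq S$ be the ideal these determinants generate. We omit the subscript when $A=[n]$.

By multilinearity, we may allow the $g_j$ to have coefficients in $S$. Writing $g_j=g_j(p_a)+(g_j-g_j(p_a))$ for some $a\in A$ shows that the determinants with $g_1=1$ already generate $J_A$. Laplace expansion gives $J_A\subseteq J_B$ for $B\subseteq A$. We abbreviate
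$$[ijkl]=\Delta_{\{i,j,k,l\}}(1,x,y,z).$$

Let $\mathcal B$ be the pullback to $X_{n,2}$ of the tautological rank $n$ bundle on the Hilbert scheme. Each $g\in\mathbb C[x,y]$ gives a section of $\mathcal B$. Where the points are distinct, evaluation identifies $\mathcal B$ with $\mathcal O^n$, and identifies $g_1\wedge\dots\wedge g_n$ with $\Delta(g_1,\dots,g_n)$.

We use the following theorems of Haiman for $d=2$.

**(P1)** [H1] We have $J^m=I^{(m)}$. The variety $X_{n,2}$ is normal, Cohen–Macaulay and finite over the Hilbert scheme. At a general point of any divisor lying over the big diagonal, exactly one pair of points coincides.

**(P2)** [H2] For all $l\ge0$, the bundle $\mathcal B^{\otimes l}$ on $X_{n,2}$ has no higher cohomology. Its global sections are spanned over $S$ by the tensors $g_1\otimes\dots\otimes g_l$.

Statement (P2) passes to direct summands of $\mathcal B^{\otimes l}$.

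## 3. Six points

**Proposition 1.** *Let $n=6$ and $d=3$, and put*
$$F=[1234]\,[3456]\,[1256],\qquad D=\Delta(1,x,y,z,x^2,y^2).$$
*Then $F\in I$ and $F$ is integral over $J$, but $FD^{m-1}\notin J^m$ for every $m\ge1$.*

*Proof.* Every pair of indices lies in one of the three brackets, so $F\in I$.

*Non-membership.* A nonzero determinant of monomials uses six distinct monomials, so it has degree at least $0+1+1+1+2+2=7$. Hence $J^m$ is generated by homogeneous polynomials $a$ of degree at least $7m$ on which every transposition acts by $(-1)^m$. The degree $7m+2$ part of $J^m$ is therefore spanned by products $au$, with $u$ a monomial of degree at most two.

Consider the operator
$$\Pi=\prod_{\tau\in\{(12),(34),(56)\}}\frac{1-(-1)^m\tau}{2}.$$
The monomial $u$ involves at most two points, so one of these three transpositions fixes it. Thus $\Pi(au)=0$.

Each of the three transpositions changes the sign of two factors of $F$ and fixes the third. So $\Pi$ fixes the nonzero polynomial $FD^{m-1}$, which has degree $7m+2$. It follows that $FD^{m-1}\notin J^m$.

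*Integrality.* By the valuative criterion, it suffices to prove $F\in JO$ for every discrete valuation ring $O$ between $S$ and its fraction field. Let $\nu$ be the valuation.

Write $p_2-p_1=te$, with $t\in O$ and $e\in O^3$ primitive. Complete $e$ to a basis of determinant one, and place the origin at $p_1$. The other two coordinates $a_1,a_2$ are affine functions over $O$ that vanish at $p_1,p_2$, and
$$[1256]=t\alpha,\qquad \alpha=a_1(p_5)a_2(p_6)-a_2(p_5)a_1(p_6).$$
Likewise, there are affine functions $b_1,b_2$ over $O$, vanishing at $p_3,p_4$, such that
$$\beta=b_1(p_5)b_2(p_6)-b_2(p_5)b_1(p_6)$$
divides $[3456]$.

The quadratic form $b\mapsto b(p_5)b(p_6)$ on the span of $b_1,b_2$ has discriminant $\beta^2$. One of its coefficients therefore has valuation at most $\nu(\beta)$. So some $b\in\{b_1,b_2,b_1+b_2\}$ satisfies $\nu(b(p_5)b(p_6))\le\nu(\beta)$.

Since $a_1b$ and $a_2b$ vanish at $p_1,\dots,p_4$,
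$$\Delta(1,x,y,z,a_1b,a_2b)=[1234]\,\alpha\,b(p_5)b(p_6).$$
This element of $JO$ divides $F$. ∎

Now let $n\ge6$ and $d\ge3$, and keep the same polynomials $F$ and $D$. Suppose that $P\in\mathbb C[\mathbf x]$, viewed as a polynomial in $x_7,\dots,x_n$, has some coefficient equal to $\pm1$. Then
$$FD^{m-1}P\notin J_{[6]}^m.\tag{1}$$
Otherwise, setting the coordinates after the third to zero and extracting that coefficient would contradict Proposition 1.

Put $P_0=\prod_{j\ge7}\prod_{i<j}(x_j-x_i)$. Using the columns $g_j=\prod_{i<j}(x-x_i)$ for $j\ge7$ gives
$$P_0J_{[6]}\subseteq J\subseteq J_{[6]}.\tag{2}$$
Thus $F'=FP_0$ is integral over $J$, and $D'=DP_0$ lies in $J$. By (1) and (2),
$$F'D'^{\,m-1}\in\overline{J^m}\setminus J^m\qquad\text{for all }m\ge1.$$
So no power of $J$ is integrally closed.

Moreover, $F'/D'$ is integral over $S[J/D']=\bigcup_mJ^m/D'^{\,m}$ but does not belong to it. This is the coordinate ring of an affine chart of $X_{n,d}$, so $X_{n,d}$ is not normal. We have shown that conditions 4 and 5 of Theorem A each imply condition 1.

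## 4. Proof of Theorem B

Setting $q_a=q_1$ for $a>2$ shows that $R(n,2)$ is a direct summand of $R(n,\ell)$. It suffices to show that $R=R(n,2)$ is not projective over $\mathbb C[\mathbf x]$.

Let $\delta\in\prod_fS$ equal $1$ at $f=(5,6)$ and $0$ elsewhere, and put
$$h=[1256]\,[3456]\prod_{j\ge7}(x_5-x_j)(x_6-x_j).$$
If some $G\in S[q_1,q_2]$ represented $h\delta$, then
$$[1234]\,h=\sum_{\sigma\in\mathfrak S_6}\operatorname{sgn}(\sigma)\,x_{\sigma(2)}y_{\sigma(3)}z_{\sigma(4)}\,G(p_{\sigma(5)},p_{\sigma(6)})\in J_{[6]}.$$
This contradicts (1), so $h\delta\notin R$.

On the other hand, take the product of one coordinate of $q_1-p_j$ for each $j\ne5$ and one coordinate of $q_2-p_j$ for each $j\ne6$. Such products show that
$$\Big(\prod_{j\ne5}I_{5j}\prod_{j\ne6}I_{6j}\Big)\delta\subseteq R.$$
Put $u=\prod_{j\ne5}(x_5-x_j)\prod_{j\ne6}(x_6-x_j)$. The polynomial $h$ lies in $I_{56}^2$ and in every $I_{5j}$ and $I_{6j}$. Hence $u'h\delta\in R$ whenever $u'$ is obtained from $u$ by deleting all copies of one irreducible factor.

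These polynomials $u'$ have greatest common divisor one. If $R$ were a summand of a free module, the coordinates of $h\delta\in R\otimes\mathbb C(\mathbf x)$ would have denominators dividing every $u'$. Then $h\delta\in R$, a contradiction.

For the second assertion, $X_{6,d}$ is regular in codimension one [E, §1] and is not normal. By Serre's criterion it is not Cohen–Macaulay. By (2), the open set $P_0\ne0$ of $X_{n,d}$ is an open subset of $X_{6,d}\times\mathbb C^{d(n-6)}$ that surjects onto $X_{6,d}$. So $X_{n,d}$ is not Cohen–Macaulay either. ∎

## 5. At most five points

We prove $I^{(m)}\subseteq J^m$ for $n\le5$ and all $d$, by induction on $m$. The case $m=0$ is trivial.

### 5.1. Reduction to five points in three-space

Both ideals are $\mathrm{GL}_d$-stable and are extended from the translation-invariant subring $\operatorname{Sym}(\mathbb C^d\otimes\mathbb C^{n-1})$. For $J$, this follows by expanding each $g_j$ about the centroid. It therefore suffices to treat a translation-invariant highest weight vector $F\in I^{(m)}$.

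Let $\lambda$ be its weight. By the Cauchy decomposition, $\lambda$ has $s\le n-1$ rows. Moreover, $F$ is a combination of products of minors of the matrix $(p_i-p_n)_{i<n}$. Each column of $\lambda$ of height $j$ contributes a $j\times j$ minor in the first $j$ coordinates. In particular, we may assume $d=s$.

If $s\le2$, we are done by (P1). If $s=n-1$, then $F$ is divisible by $\det(p_i-p_n)_{i<n}$. This determinant lies in $J$ and has order exactly one along each diagonal. The quotient lies in $I^{(m-1)}=J^{m-1}$, so $F\in J^m$.

There remains the case $n=5$, $d=3$. Put
$$w_i=(-1)^i[1\cdots\hat\imath\cdots5],\qquad\mathfrak a=(w_1,\dots,w_5),$$
so that
$$\sum_iw_i\,g(p_i)=\pm\Delta(1,x,y,z,g).\tag{3}$$
In particular, $\sum w_i=0$ and $\sum w_ip_i=0$.

Our $F$ has degree $\lambda_3$ in $z_1,\dots,z_5$ and lies in $\mathfrak a^{\lambda_3}$. We treat $\lambda_3\le m$ in §5.2. In §§5.3–5.5 we prove $\mathfrak a^{m+1}\cap I^{(m)}\subseteq J^m$, which covers $\lambda_3>m$.

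### 5.2. Small degree in $z$

**Lemma 2.** *If $F\in I^{(m)}$ is homogeneous of degree $k\le m$ in the $z_i$, then $F\in J^m$.*

*Proof.* On the locus of distinct points in $X_{n,2}$, regard $z_1,\dots,z_n$ as the fibre coordinates of $\mathcal B=\mathcal O^n$, with basis $e_1,\dots,e_n$. Then $F\cdot(e_1\wedge\dots\wedge e_n)^m$ is a rational section of
$$\operatorname{Sym}^k\mathcal B^*\otimes(\det\mathcal B)^m=\operatorname{Sym}^k\big(\textstyle\bigwedge^{n-1}\mathcal B\big)\otimes(\det\mathcal B)^{m-k}.$$

At the generic point of the divisor where points $i$ and $j$ collide, $t=x_i-x_j$ is a uniformizer and divides $y_i-y_j$. There $\mathcal B$ has the basis $e_i+e_j$, $te_i$, and $e_l$ for $l\ne i,j$. The dual coordinates are $z_j$, $(z_i-z_j)/t$, and the $z_l$.

Since $F\in I_{ij}^m$, it is divisible by $t^m$ in these coordinates. Since $t\,e_1\wedge\dots\wedge e_n$ generates $\det\mathcal B$, our section is regular along this divisor. By (P1), it is regular everywhere.

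The displayed bundle is a summand of $\mathcal B^{\otimes(mn-k)}$. By (P2), $F$ is a polynomial combination of products of $k$ determinants $\Delta(g_1,\dots,g_{n-1},z)$ and $m-k$ determinants $\Delta(g_1,\dots,g_n)$. ∎

### 5.3. The case $m=1$

Let $F=\sum h_iw_i\in\mathfrak a\cap I$. At a general point of $\{p_i=p_j\}$ we have $w_i=-w_j\ne0$, and the other $w_l$ vanish. Hence $h_i\equiv h_j\pmod{I_{ij}}$.

Introduce one more point $q$, and regard $h_i$ as a function on the subspace $\{q=p_i\}$. These are coordinate subspaces for the coordinates $q,p_1-q,\dots,p_5-q$. The $h_i$ agree on pairwise intersections, so they glue, monomial by monomial, to some $G\in S[q]$ with $G(p_i)=h_i$. By (3),
$$F=\pm\Delta(1,x,y,z,G)\in J.$$

### 5.4. The space of affine relations

For higher powers we need two lemmas. Write $w_B=\prod_{i\in B}w_i$.

**Lemma 3.** *If $B\subseteq[4]$ and $|B|=s\ge2$, then $w_BJ_B\subseteq J^{s-1}$.*

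*Proof.* For $a\in S^4$, put $u(a)=\sum_{i\le4}w_ia_i(p_i-p_5)\in S^3$. The Cauchy–Binet formula gives
$$\det\big(u(a),u(a'),u(a'')\big)=\pm w_1w_2w_3w_4\det(\mathbf 1,a,a',a'').$$
Take $s-1$ of the three vectors to be the value vectors of polynomials $g_2,\dots,g_s$. Their images under $u$ have entries in $J$, by (3).

Take the other vectors to be the unit vectors indexed by $l\in[4]\setminus B$. Their images are $w_l(p_l-p_5)$. Cancelling these factors $w_l$ gives $w_B\Delta_B(1,g_2,\dots,g_s)\in J^{s-1}$. ∎

For $A\subseteq[5]$ with $|A|\ge3$, define
$$T_A=\Big\{(p,[c])\in(\mathbb C^3)^5\times\mathbb P^4:\ \sum c_i=0,\ \ \sum c_ip_i=0,\ \ c_i=0\text{ for }i\notin A\Big\}.$$
This is a vector bundle over $\mathbb P^{|A|-2}$.

For $i,j\in A$, the fibre over $[e_i-e_j]$ is the diagonal $\{p_i=p_j\}$. The *order at $ij$* of a section of $\mathcal O(k)$ on $T_A$ is its vanishing order along this fibre. Orders add under multiplication and do not decrease under restriction to a smaller $T_{A'}$. For $l\in A$, the section $c_l$ has order zero at $ij$ if $l\in\{i,j\}$, and order one otherwise.

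Call $\mu(g)=\sum c_ig(p_i)$ a *moment*. A moment has order at least one at every pair. Let $M^k$ be the $S$-span of the products of $k$ moments.

**Lemma 4.** *Let $B\subseteq A$ with $|A|\in\{3,4\}$ and $|A\setminus B|\le1$, and let $k\ge0$. Suppose that $G\in H^0(T_A,\mathcal O(k))$ has order at least $k$ at all pairs in $A$, and at least $k+1$ at all pairs in $B$. Then $G$ is the restriction of an element of $J_BM^k$.*

*Proof.* **Case 1: $A=\{1,2,3\}$.** On $T_A$ we can write
$$p_2-p_3=c_1v,\qquad p_3-p_1=c_2v,\qquad p_1-p_2=c_3v,$$
where $v$ is a triple of sections of $\mathcal O(-1)$. The ring $\bigoplus_{j\in\mathbb Z}H^0(T_A,\mathcal O(j))$ is the polynomial ring in $c_1,c_2,v,p_1,p_4,p_5$. For $e\ge0$, its part of degree $-e$ is spanned over $S$ by the monomials of degree $e$ in $v$.

Put $\pi=c_1c_2c_3$. For a linear form $g$,
$$\mu(g^2)=-\pi g(v)^2,\qquad\Delta_{\{2,3\}}(1,g)=-c_1g(v),\qquad\Delta_A(1,g,g^2)=\pm\pi g(v)^3.$$
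If $B=\{2,3\}$, then $G=\pi^kc_1G'$ with $\deg G'=-2k-1$. If $B=A$, then $G=\pi^{k+1}G'$ with $\deg G'=-2k-3$. Powers of linear forms span all forms in $v$, so in both cases $G\in J_BM^k$.

**Preparation for $A=\{1,2,3,4\}$.** Split off $p_5$ and the centroid of the other four points as free parameters. What remains of $T_A$ is the direct sum of three copies of a rank two bundle on $\mathbb P^2$. By the Cauchy decomposition, the sections of $\mathcal O(k)$ on it involve only $\mathrm{GL}_3$-representations with at most two rows.

The hypothesis and the conclusion are both $\mathrm{GL}_3$-stable, so we may assume that $G$ involves neither $z$ nor $p_5$. Then $G$ lives on the analogue of $T_A$ for four points in the plane.

That variety maps to $(\mathbb C^2)^4$, isomorphically away from the collinear locus, which has codimension two. The inverse is $c_i=w_i':=(-1)^i\Delta_{A\setminus\{i\}}(1,x,y)$. Substituting $c=w'$ identifies $G$ with a polynomial having the same orders along the diagonals. It identifies $\mu(g)$ with $\pm\Delta_A(1,x,y,g)$.

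By compactness of $\mathbb P^2$, this polynomial is locally $O(|w'|^k)$. So it vanishes to order at least $k$ along the collinear locus. If $k=0$, the lemma now follows from (P1) for the points of $B$.

**Case 2: $|A|=4$ and $B=A$.** By (P1), $G\in J_A^{k+1}$, so $G$ gives a section of $(\det\mathcal B)^{k+1}$ on $X_{4,2}$.

The map $(1,x,y):\mathcal O^3\to\mathcal B$ has rank at least two everywhere, because $x,y$ generate each fibre as an algebra. Locally it is therefore the sum of an identity map of rank two and a map $(s,t):\mathcal O\to\mathcal O^2$.

Its degeneracy scheme $Z=\{s=t=0\}$ lies over the subschemes contained in a line, so it has codimension two. Since $X_{4,2}$ is Cohen–Macaulay, $s,t$ is a regular sequence, and $\mathcal O/\mathcal I_Z^k$ has no embedded points.

Nonreduced collinear subschemes have codimension three. Hence, at each of its generic points, $Z$ is the smooth locus of distinct collinear points. It follows that
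$$G\in H^0\big(\mathcal I_Z^k\otimes(\det\mathcal B)^{k+1}\big).$$

The map $g\mapsto1\wedge x\wedge y\wedge g$ gives a finite complex
$$\cdots\to\textstyle\bigwedge^2\mathcal O^3\otimes\operatorname{Sym}^{k-2}\mathcal B\to\mathcal O^3\otimes\operatorname{Sym}^{k-1}\mathcal B\to\operatorname{Sym}^k\mathcal B\to\mathcal I_Z^k\otimes(\det\mathcal B)^k\to0.$$
It is exact. Indeed, in a suitable local basis $b_1,\dots,b_4$ of $\mathcal B$, it is a strand of the Koszul complex of the regular sequence $b_1,\ b_2,\ sb_3+tb_4$, and $\operatorname{Sym}^k\mathcal I_Z=\mathcal I_Z^k$.

Tensor the complex with $\det\mathcal B$. By (P2), all terms before the last have no higher cohomology, so $G$ lifts to $H^0(\operatorname{Sym}^k\mathcal B\otimes\det\mathcal B)$. The spanning statement in (P2) now gives $G\in J_AM^k$.

**Case 3: $|A|=4$, $A=B\sqcup\{a\}$ and $k\ge1$.** By Case 1, we may subtract an element of $J_BM^k$ so that $G$ vanishes on $T_B$. This preserves the hypotheses.

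Now $G=c_aG'$, where $G'$ has degree $k-1$ and order at least $k$ at all pairs in $A$. Case 2 gives $G'\in J_AM^{k-1}$.

Finally, $c_aJ_A\subseteq J_BM^1$ on $T_A$. To see this, replace row $a$ of a determinant $\Delta_A$ by $\sum_ic_i\cdot(\text{row }i)$, and expand along that row. ∎

### 5.5. The case $m\ge2$

Put $T=T_{[5]}$. The map $T\to(\mathbb C^3)^5$ is an isomorphism away from the coplanar locus, with inverse $c=w$. The coplanar locus has codimension two and contains no diagonal. So substituting $c=w$ sends a section of any $\mathcal O(k)$, $k\in\mathbb Z$, to a polynomial with the same orders along the diagonals. By (3), it sends $M^k$ into $J^k$.

Let $F\in\mathfrak a^{m+1}\cap I^{(m)}$. Regard it as a section of $\mathcal O(m+1)$ on $T$ with order at least $m$ at every pair. For $B\subseteq[4]$ with $2\le|B|\le m+1$, put
$$c_B=\prod_{i\in B}c_i,\qquad N_B=c_BJ_BM^{m+1-|B|}.$$
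By Lemma 3, substitution sends $N_B$ into $J^m$. We may therefore subtract elements of $N_B$ from $F$, and doing so preserves the order conditions. Elements of $N_B$ vanish on $T_{B'\cup\{5\}}$ unless $B\subseteq B'$.

We first treat each $B$ of size $s=2$, and then each $B$ of size $s=3$. When we reach $B$, the restriction of $F$ to $T_{B\cup\{5\}}$ has the form $c_BG$. For $s=2$ this follows from the order conditions, and for $s=3$ it follows from the preceding stage.

The section $G$ has degree $k=m+1-s\ge0$. Since $c_B$ has order $s-1$ at the pairs containing $5$, the order of $G$ there is at least $k$. Since $c_B$ has order $s-2$ at the pairs in $B$, the order of $G$ there is at least $k+1$.

By Lemma 4, we can subtract an element of $N_B$ so that $F$ vanishes on $T_{B\cup\{5\}}$. This preserves the vanishing already arranged.

After both stages, $F$ vanishes on the four divisors $c_1=0,\dots,c_4=0$. Thus $F=c_1c_2c_3c_4G$ on $T$.

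If $m=2$, we are done: $w_4\in J_{[3]}$, so $w_1w_2w_3w_4\in J^2$ by Lemma 3.

Let $m\ge3$. Then $G$ has degree $m-3$, order at least $m-3$ at all pairs, and order at least $m-2$ at the pairs in $[4]$. Apply Lemma 4 with $A=B=[4]$. After subtracting an element of $N_{[4]}$ from $F$, we have $G=c_5G'$, where $G'$ has order at least $m-3$ at every pair.

Now substitute $c=w$. By induction, $G'\in I^{(m-3)}=J^{m-3}$. Since $w_5\in J_{[4]}$, Lemma 3 gives
$$F=w_{[4]}\,w_5\,G'\in J^3J^{m-3}=J^m.$$
This completes the induction.

**End of the proof of Theorem A.** Condition 1 implies condition 3 by the above, by (P1), and by the elementary case $d=1$. Condition 3 implies condition 2, which implies condition 4. Each $I^{(m)}$ is integrally closed, so condition 3 makes the Rees algebra of $J$ normal and implies condition 5. Section 3 showed that conditions 4 and 5 each imply condition 1. ∎

## 6. An application to secant varieties

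Let $Y$ be a smooth projective variety embedded by $L=L_1\otimes L_2$. Let $\sigma_r$ be the closure of the union of the spans of $r$ points of $Y$.

For $L_1,L_2$ sufficiently ample, Agostini and Park [AP] proved that $I(\sigma_r)$ is generated by the $(r+1)$-minors of the multiplication matrix $H^0(L_1)\otimes H^0(L_2)\to H^0(L)$ when $r\le2$ or $\dim Y\le2$. These are cases of a conjecture of Sidman and Smith. Theorem A gives the next case.

**Corollary C.** *Let $L_1,L_2$ be sufficiently ample and $r\le4$. In every dimension, the minors span $I(\sigma_r)_{r+1}$. For $r=3$ they generate $I(\sigma_3)$.*

*Proof.* Put $n=r+1$. Let $\mathcal I$ be the ideal sheaf of the big diagonal of $Y^n$, let $\pi:Y^n\to Y^n/\mathfrak S_n$ be the quotient map, and put $\mathcal A=(\pi_*\mathcal O)^{\mathrm{sgn}}$. As in [C], polarization gives
$$I(\sigma_r)_n=H^0(Y^n,L^{\boxtimes n}\otimes\mathcal I)^{\mathfrak S_n}.$$

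Any finite subset of $Y$ has a neighbourhood with an étale map to affine space that is injective on the subset. By Theorem A, $\mathcal I$ is therefore generated by $\mathcal A$. Averaging shows that $\mathcal A\otimes\mathcal A\to(\pi_*\mathcal I)^{\mathfrak S_n}$ is surjective.

We finish as in [AP]. Twist the two factors by the descents of $L_1^{\boxtimes n}$ and $L_2^{\boxtimes n}$. By Fujita vanishing [AP, §2.2], the map
$$\textstyle\bigwedge^nH^0(L_1)\otimes\bigwedge^nH^0(L_2)\to I(\sigma_r)_n$$
is surjective. Its image is the span of the minors. Finally, $I(\sigma_3)$ is generated by quartics when $L$ is sufficiently ample [CLPS, Theorem B]. ∎

## References

[AP] D. Agostini and J. Park, *Determinantal ideals of secant varieties*, arXiv:2510.01895.

[C] J. Choe, *Quadratic equations of tangent varieties via four-way tensors of linear forms*, arXiv preprint, October 2025.

[CLPS] D. Choi, J. Lacini, J. Park and J. Sheridan, *Singularities and syzygies of secant varieties of smooth projective varieties*, arXiv:2502.19703.

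[E] E. Ercan, *Counterexamples to Haiman's conjectures in every dimension greater than two*, arXiv:2611.41207.

[H1] M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001), 941–1006.

[H2] M. Haiman, *Vanishing theorems and character formulas for the Hilbert scheme of points in the plane*, Invent. Math. 149 (2002), 371–407.

[L] K. Lee, *The singularities of the principal component of the Hilbert scheme of points*, J. Algebra 324 (2010).
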